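\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\bK}{\mathbf K}
\newcommand{\rhq}{\rho_{\mathrm q}}
\newcommand{\rhh}{\rho_{\mathrm h}}
\newcommand{\smin}{s_{\min}}
\newcommand{\vol}{\operatorname{vol}}

\title{Lepski's Method and Minimax Estimation of the Bayes Risk\\ and the Optimal Treatment Value}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Estimating the Bayes risk of a classification problem, or the value of the best treatment rule in a randomized trial, amounts to estimating $\int f_+$ for a signed density $f$. We determine the minimax rate when $f$ is a H\"older function of $d\ge3$ variables, of smoothness $s>1$, whose gradient does not vanish on the decision boundary. The exponent of the root mean squared error is
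\[
\min\Big\{\frac12,\ \frac{4s}{4s+d+1},\ \frac{s(s+1)}{2s+d}\Big\}.
\]
Our bounds match up to constants when the last entry exceeds the minimum, and up to logarithms otherwise. For $d\ge6$ the rate $n^{-1/2}$ is attainable exactly when $s\ge(d+1)/4$. First order methods need $s\ge d/2$, and we show that $d/2$ cannot be lowered under the usual margin condition alone. The estimator is a fourth order U-statistic. We adapt to $s$ by a modification of Lepski's method in which a quadratic statistic selects the truncation of all higher order terms, and we find the exact price of adaptation in the regime governed by the second entry.
\end{abstract}

\section*{Introduction}

The performance of the best possible decision rule is often of as much interest as the rule itself. Let $(X_1,Z_1),\dots,(X_n,Z_n)$ be i.i.d., where $X$ has density $p$ and $|Z|\le1$. Put $f(x)=p(x)\E[Z\mid X=x]$. We study estimation of
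\[
\Phi(f)=\int f_+=\sup_A\E\,[Z\,1_A(X)].
\]
In binary classification with $Z=2Y-1$, the Bayes risk is $P(Y=1)-\Phi(f)$. If the two labels are equally likely, $2\Phi(f)$ is the total variation distance between the class distributions. In a randomized trial, let $Z$ be the inverse probability weighted contrast. Then $f$ is the covariate density times the conditional treatment effect, and $\Phi(f)$ is the gain of the best treatment rule over treating nobody.

Without assumptions the Bayes risk cannot be estimated at any rate \cite{ADG}. Smoothness alone helps little. In white noise, the $L_1$ norm of an $s$-smooth function is only logarithmically easier to estimate than the function \cite{LNS,HJM}. Faster rates require a condition near the decision boundary $\{f=0\}$. The standard one is the margin condition $\vol\{0<|f|\le t\}\lesssim t$, under which a plug-in rule has regret of order $n^{-2s/(2s+d)}$ \cite{AT}. Evaluating that rule on fresh data estimates $\Phi(f)$ with error $n^{-1/2}+n^{-2s/(2s+d)}$. This gives root-$n$ inference when $s>d/2$, as in the theory of Luedtke and van der Laan \cite{LvdL}; see \cite{WAS} for an approach by smoothing.

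The usual reason for the margin condition to hold is that $\nabla f$ does not vanish on the boundary. Under this assumption, \cite{FHN,CG} differentiate functionals of level sets by means of surface integrals, and \cite{CCG} obtain root-$n$ inference for the optimal welfare. To our knowledge no existing result goes below $s=d/2$. It has remained open whether $d/2$ is the true threshold, and what the minimax rate is below it.

The corresponding questions are well understood for $\int T(f)$ with $T$ smooth. There the threshold is $d/4$, and terms up to third order are needed below it \cite{BR,BM,KP,TLRV}. Adaptation for the quadratic functional costs a logarithm \cite{EL,GN08}. Mukherjee, Tchetgen Tchetgen and Robins \cite{MTR} extended adaptation to general smooth $T$. Their idea is to run Lepski's tests on a second order U-statistic, for which exponential inequalities are available, and to hand the selected resolution to the higher order estimator. The latter then needs only moment bounds, which they obtain by binning the sample space. Their theory does not cover $T(x)=x_+$.

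We carry this idea over to $\Phi$, whose curvature is concentrated on an unknown hypersurface. Write
\[
\rhq(s)=\frac{4s}{4s+d+1},\qquad \rhh(s)=\frac{s(s+1)}{2s+d}.
\]
Our contributions are the following.
\begin{enumerate}
\item The minimax exponent is $\min\{1/2,\rhq(s),\rhh(s)\}$. Both $\rhq(s)$ and $\rhh(s)$ exceed $2s/(2s+d)$ for every $s>1$. The root-$n$ threshold is $\max\{(d+1)/4,\sqrt{d/2}\}$, and above it our estimator is asymptotically normal. For $d=10$, for instance, the required smoothness drops from $5$ to $2.75$.
\item One estimator works for all $s\ge\smin>1$. Where $\rhq$ is the strict minimum, it pays a factor $(\log n)^{\rhq/2}$, and this factor is necessary.
\item Under the margin condition alone, the exponent $2s/(2s+d)$ cannot be improved. The gain is therefore due to the geometry of the boundary.
\end{enumerate}

Section 1 explains the main idea, and Section 2 fixes notation. Section 3 constructs a family of estimators and bounds their error. Sections 4 and 5 treat known and unknown smoothness. Section 6 gives the lower bounds, and Section 7 lists what remains open. The proofs are in the appendices.

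\section{Heuristics of the Main Idea}

This section is informal and is not used in the proofs. Let $\hat f$ be a pilot estimator, $\hat\Sigma=\{\hat f=0\}$ and $h=f-\hat f$. The regret of the rule $\{\hat f>0\}$ is
\[
\Phi(f)-\int_{\{\hat f>0\}}f\approx\frac12\int_{\hat\Sigma}\frac{h^2}{|\nabla\hat f|}+\cdots.
\]
We estimate the regret and add it to the first order estimator. The part of $h$ at resolution $K$ contributes $K^{-2s}$ to the quadratic term. Only about $K^{d-1}$ wavelets of that resolution meet $\hat\Sigma$, so this contribution can be estimated with standard deviation $K^{(d+1)/2}/n$. Balancing the two gives $\rhq$.

A second obstruction has no analogue for smooth $T$. The boundary can be located only to within $\eta=n^{-s/(2s+d)}$. In a window of that width, $f$ may oscillate with amplitude $\eta^s$. As a function of the position of the boundary, $\Phi$ then has a component of size $\eta^{s+1}$ that no low degree polynomial captures. This gives $\rhh$.

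The term of order $m$ in the expansion involves $m-2$ derivatives across $\hat\Sigma$. Terms of order three and four must therefore be estimated. Their kernels are random surface integrals, and we avoid proving tail bounds for them. Following \cite{MTR}, we test only a simple quadratic statistic, namely the energy of the wavelets that meet $\hat\Sigma$.

The bias of a higher order term is not bounded by a multiple of the quadratic bias here, because of the derivatives. However, each omitted term contains a factor that the energy controls. We show that the gain in this one factor makes up for the harsher truncation that is chosen when the energy is small.

\section{Notation}

\subsection{The model}
We work on the torus $\T^d$, with $d\ge3$ and $s>1$. (For $d\le2$ the first order estimator already has rate $n^{-1/2}$.) Let $C^s$ be the H\"older space of functions whose derivatives of order $\lceil s\rceil-1$ have H\"older exponent $s+1-\lceil s\rceil$. The class $\cP_s(B)$ consists of the laws of $(X,Z)\in\T^d\times[-1,1]$ for which
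\[
p\le B,\qquad \|f\|_{C^s}\le B,\qquad |f|+|\nabla f|\ge 1/B\ \text{ on }\T^d .
\]
Put $\bar s=(d+2)/4$. Then $\rhq(\bar s)>1/2$ and $\rhh(\bar s)>1/2$. The classes are nested up to a constant factor in $B$, so in upper bounds we may replace $s$ by $\min(s,\bar s)$.

We write $\|U\|_P=(\E_PU^2)^{1/2}$. The symbol $\lesssim$ hides constants that may depend on $d$, $B$, the wavelet basis and the smoothness parameters. The symbol $\lessapprox$ also hides a fixed power of $\log n$. Throughout, $n$ is sufficiently large.

\subsection{Wavelets}
We use periodized tensor Daubechies wavelets of class $C^{d+4}$; see \cite[Chapter 4]{GN16}. Resolutions are powers of two. Given a base resolution $L$, let $\Psi_L$ be the set of scaling functions of resolution $L$. For $K>L$, let $\Psi_K$ be the set of wavelets added in passing from resolution $K/2$ to $K$. Write $\theta_\psi=\int f\psi=\E[Z\psi(X)]$, and let $f_K$ be the projection of $f$ at resolution $K$. We use two standard facts.
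\begin{itemize}
\item[(W1)] Each $\psi\in\Psi_K$ is supported in a cube of side $O(1/K)$, and any cube of side $1/K$ meets $O(1)$ of these cubes. Also $|\nabla^k\psi|\lesssim K^{d/2+k}$ for $k\le4$.
\item[(W2)] If $K>L$ and $\psi\in\Psi_K$, then $\int\psi=0$ and $|\theta_\psi|\lesssim K^{-s-d/2}$.
\end{itemize}

\subsection{Boundary integrals}
Let $g\in C^4$ have no critical point on $\Sigma_g=\{g=0\}$. For $2\le m\le5$ define
\[
D_gu=-\operatorname{div}\Big(u\,\frac{\nabla g}{|\nabla g|^2}\Big),\qquad
\Gamma_m(g;u)=\int_{\Sigma_g}\frac{D_g^{\,m-2}u}{|\nabla g|}\,d\mathcal H^{d-1},
\]
where $\mathcal H^{d-1}$ is surface measure. By Lemma \ref{lem:taylor}, $\Gamma_m(g;h^m)$ is the $m$th derivative of $\Phi$ at $g$ in the direction $h$.

\section{A Fourth Order Estimator and a General Result}

Split the data into seven subsamples, numbered $0,\dots,6$. Since only constants are affected, we let $n$ denote the size of each. The estimator has two indices $1<s_0\le\sigma\le\bar s$. The first is a lower bound on the smoothness and sets the pilot. The second sets the truncation. Choose resolutions
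\[
L\asymp n^{1/(2s_0+d)},\qquad H\asymp L^{s_0}.
\]
Let $\hat\theta^{(i)}_\psi$ be the mean of $Z\psi(X)$ in subsample $i$. The pilot is $\hat f=\sum_{\psi\in\Psi_L}\hat\theta^{(0)}_\psi\psi$, and its regret is $R=\Phi(f)-\int_{\{\hat f>0\}}f$. For $L\le K\le H$ put
\[
h_K=\sum_{\psi\in\Psi_K}\theta_\psi\psi-1\{K=L\}\hat f .
\]
Thus $\sum_Kh_K=f_H-\hat f$. Define $\hat h^{(i)}_K$ in the same way, with $\hat\theta_\psi^{(i)}$ in place of $\theta_\psi$.

For a tuple $\bK=(K_1,\dots,K_m)$ of resolutions in $[L,H]$, with $m\in\{2,3,4\}$, let
\[
T_\bK=\Gamma_m(\hat f;h_{K_1}\cdots h_{K_m}),\qquad
\hat T_\bK=\Gamma_m(\hat f;\hat h^{(1)}_{K_1}\cdots\hat h^{(m)}_{K_m}).
\]
Given the pilot, $\hat T_\bK$ is a decoupled U-statistic with mean $T_\bK$. Independent subsamples are used in this way in \cite{Nem}.

All rules and bounds below are invariant under permutations of $\bK$, and we state them for $K_1\ge\dots\ge K_m$. Put
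\[
N(\bK)=n^{-m/2}K_1^{m-3/2}(K_2\cdots K_m)^{d/2},\qquad Q=n^{2/(4\sigma+d+1)}.
\]
Note that $Q^{-2\sigma}=Q^{(d+1)/2}/n=n^{-\rhq(\sigma)}$. A tuple is \emph{kept} if
\begin{align*}
m=2:&\qquad K_2=L\quad\text{or}\quad K_1K_2^{d-1}\le Q^d,\\
m=3,4:&\qquad N(\bK)\le n^{-\rhq(\sigma)}(\log n)^{-6}.
\end{align*}
Truncation along hyperbolic regions of this kind goes back to \cite{KP,RLTV}. Summing over all kept ordered tuples, set
\[
\hat R=\sum_{m=2}^4\frac1{m!}\sum_{\bK\text{ kept}}\hat T_\bK,\qquad
\hat\Phi(s_0,\sigma)=\frac1n\sum_{i\in\text{subsample }6}Z_i1\{\hat f(X_i)>0\}+\hat R .
\]
We put $\hat R=0$ if $\hat f$ has a critical point on $\hat\Sigma=\Sigma_{\hat f}$, and we truncate $\hat\Phi$ to $[0,1]$.

Let $\Lambda_K$ be the set of $\psi\in\Psi_K$ whose supporting cube meets $\hat\Sigma$. For $K>L$, the \emph{boundary energy} $e_K^2$ and its detection level $\tau_K^2$ are
\[
e_K^2=K\sum_{\psi\in\Lambda_K}\theta_\psi^2,\qquad \tau_K^2=\frac{K^{(d+1)/2}\sqrt{\log n}}{n}.
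\]
By Bernstein's inequality, for a suitable $C$ the event
\[
\mathcal E=\Big\{\max_{\psi\in\Psi_L}|\hat\theta^{(0)}_\psi-\theta_\psi|\le C\sqrt{\log n/n}\Big\}
\]
has probability at least $1-1/n$. The next theorem says that a bound on the energy is enough to justify the truncation of all orders.

\begin{theorem}\label{thm:general}
Given $\smin\in(1,\bar s]$, there is $\gamma_0=\gamma_0(d,\smin)>0$ with the following property. Let $\smin\le s_0\le s\le\sigma\le\bar s$ and $P\in\cP_s(B)$. Fix a pilot in $\mathcal E$. Suppose that, with $\iota=0$ or $\iota=1$,
\begin{equation}\label{eq:energy}
e_K\lesssim K^{-\sigma}+\iota\min(\tau_K,K^{-s}),\qquad L<K\le H .
\end{equation}
Then $\hat R-R=\beta+\xi$, where $\beta$ is nonrandom given the pilot and, conditionally on the pilot,
\[
|\beta|\lessapprox n^{-\rhh(s_0)}+n^{-\rhq(s_0)-\gamma_0},\qquad
\|\xi\|_P\lesssim n^{-\rhq(s)}+\iota\Big(\frac{\sqrt{\log n}}n\Big)^{\rhq(s)} .
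\]
The constants are uniform in $\sigma$.
\end{theorem}

\section{Minimax Estimation of $\int f_+$}

When $s$ is known, take $s_0=\sigma=\min(s,\bar s)$. Then \eqref{eq:energy} holds with $\iota=0$.

\begin{theorem}\label{thm:upper}
For all $s>1$ and $B\ge1$ there is a constant $C$ such that this estimator satisfies
\[
\sup_{P\in\cP_s(B)}\|\hat\Phi-\Phi(f)\|_P\le C\Big\{n^{-1/2}+n^{-\rhq(s)}+(\log n)^Cn^{-\rhh(s)}\Big\}.
\]
\end{theorem}

Above the root-$n$ threshold the estimator behaves like an oracle that knows the optimal rule.

\begin{cor}\label{cor:clt}
Let $s>\max\{(d+1)/4,\sqrt{d/2}\}$ and $P\in\cP_s(B)$. Out of $n$ observations in total, give $\lfloor n/\log n\rfloor$ to each of the subsamples $0,\dots,5$, and the rest to subsample $6$. Then
\[
\sqrt n\,(\hat\Phi-\Phi(f))\Rightarrow N\big(0,\operatorname{Var}[Z\,1\{f(X)>0\}]\big),
\]
where $\hat\Phi$ is taken before truncation to $[0,1]$.
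\end{cor}

\section{Adaptive Estimation by a Modification of Lepski's Method}

Fix $s_0$. From subsample $5$ compute the second order U-statistics
\[
\hat e_K^2=\frac K{n(n-1)}\sum_{i\ne j}Z_iZ_j\sum_{\psi\in\Lambda_K}\psi(X_i)\psi(X_j),
\qquad L<K\le\min\{H,n^{2/(d+5)}\}.
\]
For a large constant $C_*$, depending on $B$, $d$ and $\smin$, define
\[
\hat s=\max\big\{\sigma\in[s_0,\bar s]:\ \hat e_K^2\le C_*(K^{-2\sigma}+\tau_K^2)\text{ for all such }K\big\},
\]
with $\hat s=s_0$ if the set is empty. The estimator $\hat\Phi(s_0,\hat s)$ has the right stochastic error for every $s\ge s_0$. Its remaining bias $\beta$ depends on $s_0$, but has a known bound. A finite grid of values of $s_0$ is enough to deal with it.

Given $\epsilon>0$, take a sufficiently fine grid $\smin=s_1<\dots<s_J=\bar s$ that does not depend on $n$. Let $\hat\Phi_j$ be the estimator just described with $s_0=s_j$, and put
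\[
t_j=n^{-\rhh(s_j)+\epsilon/2}+n^{-\rhq(s_j)-\gamma_0/2}.
\]
Set $\tilde\Phi_J=\hat\Phi_J$. For $j=J-1,\dots,1$, let $\tilde\Phi_j$ be the point of $[\hat\Phi_j-t_j,\hat\Phi_j+t_j]$ nearest to $\tilde\Phi_{j+1}$. This last step is a form of the interval rule of \cite{GoN}.

\begin{theorem}\label{thm:adapt}
Let $\smin\in(1,\bar s]$, $B\ge1$ and $0<\epsilon<\rhh(\bar s)-1/2$. For every $s\ge\smin$,
\[
\sup_{P\in\cP_s(B)}\|\tilde\Phi_1-\Phi(f)\|_P\lesssim n^{-1/2}+\Big(\frac{\sqrt{\log n}}n\Big)^{\rhq(s)}+n^{-\rhh(s)+\epsilon}.
\]
\end{theorem}

\section{Lower Bounds}

All lower bounds use a uniform $X$ and $Z\in\{-1,1\}$. The Bayes risk and the optimal treatment value differ from $\mp\Phi(f)$ by a mean. Hence the upper bounds above, and the lower bounds that are slower than $n^{-1/2}$, also apply to those two quantities.

Fix a smooth $1$-periodic function $F$ with $|F|\le1/4$, $|F|+|F'|>0$ and $F(u)=u$ on $[-1/8,1/8]$. Let $P_0$ be the law with $f_0(x)=F(x_1)$. Below, $B\ge B_0(s,d)$, where $B_0$ is a sufficiently large constant.

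\begin{theorem}\label{thm:lower}
For every $s>1$,
\[
\inf_{\hat\Phi}\sup_{P\in\cP_s(B)}\|\hat\Phi-\Phi(f)\|_P\gtrsim n^{-1/2}+n^{-\rhq(s)}+(\log n)^{-(s+1)}n^{-\rhh(s)}.
\]
Moreover, if an estimator satisfies $\|\hat\Phi-\Phi(f_0)\|_{P_0}\lesssim n^{-\rhq(s)-\gamma}$ for some $\gamma>0$, then
\[
\sup_{P\in\cP_s(B)}\|\hat\Phi-\Phi(f)\|_P\gtrsim\Big(\frac{\sqrt{\log n}}n\Big)^{\rhq(s)}.
\]
\end{theorem}

Together with Theorem \ref{thm:upper}, the first part gives the rates announced in the abstract. For $d\ge6$ we have $\rhh((d+1)/4)>1/2$, so the rate is $n^{-1/2}$ if and only if $s\ge(d+1)/4$.

Suppose that $\rhq(s)<\min\{1/2,\rhh(s)\}$. Any estimator that attains the minimax exponent on a smoother class containing $P_0$ satisfies the hypothesis of the second part. Thus Theorem \ref{thm:adapt} is sharp in this regime.

The last result shows that the gradient condition cannot be replaced by the margin condition that it implies.

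\begin{prop}\label{prop:margin}
Let $1<s<d/2$. Let $\mathcal M_s(B)$ be defined like $\cP_s(B)$, with the gradient condition replaced by $\vol\{|f|\le t\}\le Bt$ for all $t>0$. For every $\epsilon>0$,
\[
\inf_{\hat\Phi}\sup_{P\in\mathcal M_s(B)}\|\hat\Phi-\Phi(f)\|_P\gtrsim n^{-2s/(2s+d)-\epsilon}.
\]
\end{prop}

\section{Discussions}

In the regime governed by $\rhh$ we have not found the exact power of the logarithm, and our adaptive estimator loses a factor $n^\epsilon$ there. For $d\in\{3,4,5\}$ this leaves root-$n$ estimability undecided at the single value $s=\sqrt{d/2}$. At $s=(d+1)/4$ we do not claim that the logarithm in Theorem \ref{thm:adapt} is needed.

Our smoothness assumption concerns the product $f=p\,\E[Z\mid X]$. It holds if both factors are smooth. A covariate density that is rougher than the regression function, or an unknown propensity score, may change the rates. So may a decision boundary that touches the edge of a non-periodic domain.

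\appendix

\section{Proof of Theorems}

\subsection*{Proof of Theorem \ref{thm:general}}

Put $a_K=K^{-s_0}$ for $K>L$, and $a_L=L^{-s_0}\sqrt{\log n}$. On $\mathcal E$, (W1) and (W2) give
\begin{equation}\label{eq:blocks}
\|\nabla^kh_K\|_\infty\lesssim K^ka_K\quad(0\le k\le4),\qquad
\|\nabla^{k+1}\hat f\|_\infty\lesssim L^k\quad(0\le k\le3).
\end{equation}
Let $\alpha=\min(1,s_0-1)/2$. Every function on the segment from $\hat f$ to $f_H$ is within $o(1)$ of $f$ in $C^{1+\alpha}$. So Lemma \ref{lem:geom} applies to all these functions, with common constants. The following three lemmas are proved in Appendix B.

\begin{lemma}\label{lem:rem}
Summing over all tuples, $\big|R-\sum_{m=2}^4\frac1{m!}\sum_\bK T_\bK\big|\lessapprox H^{-1-s_0}+H^{-5}L^3$.
\end{lemma}

\begin{lemma}\label{lem:tuple}
Conditionally on the pilot, $\|\hat T_\bK-T_\bK\|_P\lesssim(\log n)^{3/2}N(\bK)$. The logarithm can be dropped if no entry of $\bK$ equals $L$. If $K_2>L$, then
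\[
|T_\bK|\lesssim e_{K_1}e_{K_2}\quad(m=2),\qquad
|T_\bK|\lesssim K_1^{m-2}e_{K_2}\prod_{i\ne2}a_{K_i}\quad(m=3,4).
\]
\end{lemma}

\begin{lemma}\label{lem:exp}
For $m\in\{3,4\}$ and $1<s\le\sigma\le\bar s$, put
\[
\vartheta_m(s,\sigma)=\frac{\{m(s-1)+2+\sigma-s\}\{m-2\rhq(\sigma)\}}{2m-3+(m-1)d}.
\]
Then $\vartheta_m(s,\sigma)\ge\vartheta_m(s,s)$. Moreover, each of
\[
\frac{5s-3}{2s+d},\qquad \frac{2(2s-1)}{4s+d+1}+\frac s{2s+d},\qquad\vartheta_3(s,s),\qquad\vartheta_4(s,s)\ \ (\text{for }s\ge2)
\]
is strictly larger than $\min\{\rhq(s),\rhh(s)\}$.
\end{lemma}

By compactness, the four differences in Lemma \ref{lem:exp} are at least some $\gamma_0>0$ on $[\smin,\bar s]$. Call a quantity \emph{admissible} if it is $\lessapprox n^{-\rhh(s_0)}+n^{-\rhq(s_0)-\gamma_0}$. We have $H^{-1-s_0}\asymp n^{-\rhh(s_0)}$ and $H^{-5}L^3\asymp n^{-(5s_0-3)/(2s_0+d)}$. So the remainder in Lemma \ref{lem:rem} is admissible.

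We put this remainder and the omitted terms of orders three and four into $\beta$. We put the stochastic error and the omitted quadratic terms into $\xi$. Note that there are $O(\log^4n)$ tuples.

\paragraph{Control of the stochastic error.}
If $K_2=L$, then
\begin{equation}\label{eq:low}
N(\bK)\lesssim n^{-1/2}H^{-1/2}\lesssim n^{-1/2-1/(2d+4)}.
\end{equation}
This is smaller, by a power of $n$, than $n^{-\rhq(\bar s)}=n^{-1/2-1/(4d+6)}$. So all such tuples are kept, and their total error is $o(n^{-\rhq(\sigma)})$. For the other kept pairs,
\[
\sum N(\bK)\lesssim n^{-1}Q^{d/2}\sum_{K_2\le Q}K_2^{1/2}\lesssim n^{-\rhq(\sigma)}.
\]
The kept tuples with $m\ge3$ contribute at most a multiple of $(\log n)^{4+3/2-6}n^{-\rhq(\sigma)}$. By Minkowski's inequality, the stochastic error has norm $\lesssim n^{-\rhq(\sigma)}\le n^{-\rhq(s)}$.

\paragraph{Control of the omitted quadratic terms.}
Let $K_*$ be the real solution of $\tau_K=K^{-s}$. Put $\omega_K=\iota\min(\tau_K,K^{-s})$ and $\omega=\iota K_*^{-s}$. Then $\omega^2=\iota(\sqrt{\log n}/n)^{\rhq(s)}$. Since $s>1$,
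\[
\sum_K\omega_K\lesssim\omega,\qquad\sum_KK\omega_K\lesssim K_*\omega .
\]
An omitted pair has $K_1>Q$ and $K_2>\max\{L,\,Q(Q/K_1)^{1/(d-1)}\}$. Since $\sigma\le d-1$, for fixed $K_1$ the sum of $e_{K_2}$ over such $K_2$ is $\lesssim Q^{-\sigma}K_1/Q+\omega$. By Lemma \ref{lem:tuple} and $\sigma\ge \smin>1$, the omitted pairs contribute at most a multiple of
\[
\sum_{K_1>Q}(K_1^{-\sigma}+\omega_{K_1})\Big(Q^{-\sigma}\frac{K_1}Q+\omega\Big)
\lesssim(Q^{-\sigma}+\omega)^2+\omega\,Q^{-\sigma}\frac{K_*}Q .
\]
The last term is bounded by the first if $K_*\le Q$ or $\iota=0$. Otherwise, as $d\ge3$,
\[
Q^{-\sigma}K_*/Q=n^{-1/2}Q^{(d+1)/4}K_*/Q\le n^{-1/2}K_*^{(d+1)/4}\le\omega .
\]
The total is therefore $\lesssim n^{-\rhq(s)}+\omega^2$, as required.

\paragraph{Control of the omitted terms of orders three and four.}
An omitted tuple has $K_2>L$ by \eqref{eq:low}. Let $G=(K_2\cdots K_m)^{1/(m-1)}$, so that $L\le G\le K_2\le K_1\le H$. Lemma \ref{lem:tuple} and \eqref{eq:energy} give
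\[
|T_\bK|\lessapprox K_1^{-s_0}(K_1/H)^{m-2}\omega_{K_2}+A(K_1,G),
\qquad A(x,y)=x^{m-2-s_0}\,y^{-(m-1)s_0-(\sigma-s_0)}.
\]

The first summand is at most $H^{-1}K_2^{1-s_0}\min(\tau_{K_2},K_2^{-s_0})$. As a function of $K$, the quantity $K^{1-s_0}\tau_K$ increases and $K^{1-2s_0}$ decreases. Evaluating at their crossing point bounds the summand, up to logarithms, by $H^{-1}n^{-2(2s_0-1)/(4s_0+d+1)}$. This is admissible by Lemma \ref{lem:exp}.

For the second summand, note that $A$ decreases in $y$ and that $A(H,L)\lesssim H^{-1-s_0}$. If $m=4$ and $s_0\le2$, then $A$ is nondecreasing in $x$, and we are done. In the other cases, define the decreasing power function $y(x)$ by
\[
n^{-m/2}x^{m-3/2}\,y(x)^{(m-1)d/2}=n^{-\rhq(\sigma)}(\log n)^{-6},
\]
and let $x_0$ be its fixed point. Since the tuple is omitted, $y(K_1)<G\le K_1$. Hence $x_0<K_1\le H$ and $A(K_1,G)\le A(K_1,y(K_1))$. The right side is a power function of $K_1$, so
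\[
A(K_1,G)\le\max\{A(x_0,x_0),\,A(H,y(H))\}.
\]
By \eqref{eq:low} we have $y(H)\ge L$, so the second entry is $\lesssim H^{-1-s_0}$. Solving for $x_0$ gives $A(x_0,x_0)\lessapprox n^{-\vartheta_m(s_0,\sigma)}$, which is admissible by Lemma \ref{lem:exp}. \qed

\subsection*{Proof of Theorem \ref{thm:upper} and Corollary \ref{cor:clt}}

We may assume $s\le\bar s$. On $\mathcal E$, Lemma \ref{lem:geom} gives $|\Lambda_K|\lesssim K^{d-1}$. By (W2),
\begin{equation}\label{eq:apriori}
e_K\lesssim K^{-s}\qquad(K>L).
\end{equation}
Thus Theorem \ref{thm:general} applies with $s_0=\sigma=s$ and $\iota=0$. Given the pilot, the average over subsample $6$ has mean $\Phi(f)-R$ and variance at most $1/n$. The event $\mathcal E^c$ adds at most $1/n$ to the mean squared error. This proves the theorem.

In the corollary, $\rhq(s)$ and $\rhh(s)$ both exceed $1/2$. So $\hat R-R=o_P(n^{-1/2})$, even with subsamples of size $n/\log n$. Since $\|\hat f-f\|_\infty\to0$ in probability and $\{f=0\}$ is a null set, the conditional variance of $Z(1\{\hat f(X)>0\}-1\{f(X)>0\})$ tends to zero in probability. The claim follows from the central limit theorem applied to subsample $6$. \qed

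\subsection*{Proof of Theorem \ref{thm:adapt}}

We may assume $s\le\bar s$. The only exponential bound that we need for a U-statistic is contained in the following lemma.

\begin{lemma}\label{lem:proxy}
Let $s_0\le s$ and fix a pilot in $\mathcal E$. If $C_*$ is large enough, then with probability at least $1-1/n$ we have $\hat s\ge s$, and \eqref{eq:energy} holds with $\sigma=\hat s$ and $\iota=1$.
\end{lemma}

Let $k$ be the largest index with $s_k\le s$. Put $\Delta_j=(|\hat\Phi_j-\Phi(f)|-t_j)_+$, which is the distance from $\Phi(f)$ to the $j$th interval. For $j\le k$, condition on subsamples $0$ and $5$, and apply Lemma \ref{lem:proxy} and Theorem \ref{thm:general}. The bias $\beta$ is at most $t_j$, and the exceptional events have probability $O(1/n)$. Hence
\[
\|\Delta_j\|_P\lesssim n^{-1/2}+(\sqrt{\log n}/n)^{\rhq(s)},\qquad j\le k.
\]
Projection onto an interval gives $|\tilde\Phi_j-\Phi(f)|\le\max\{|\tilde\Phi_{j+1}-\Phi(f)|,\Delta_j\}$. Also $|\tilde\Phi_k-\Phi(f)|\le\Delta_k+2t_k$. Therefore
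\[
|\tilde\Phi_1-\Phi(f)|\le2t_k+\sum_{j\le k}\Delta_j .
\]
Choose the grid so that $\rhh$ changes by at most $\epsilon/2$, and $\rhq$ by at most $\gamma_0/2$, between neighbouring points. Then $t_k\le n^{-\rhh(s)+\epsilon}+n^{-\rhq(s)}$. Since $J$ is fixed, the theorem follows. \qed

\subsection*{Proof of Theorem \ref{thm:lower}}

For the term $n^{-1/2}$, compare $f_0$ with $f_0+cn^{-1/2}u$, where $u\ge0$ is a smooth bump supported in $\{f_0>0\}$. Le Cam's two point method applies.

For the other terms, write $x=(x_1,x')$ and let $K$ be a large integer. Divide the slab $|x_1|\le1/(2K)$ into $K^{d-1}$ cubes with centres $(0,x'_\nu)$, and put
\[
b_\nu(x)=u(Kx_1)\,v(K(x'-x_\nu')),\qquad \delta=c_0K^{-s}.
\]
Here $u$ and $v$ are smooth, bounded by $1$, and supported in $(-\frac12,\frac12)$ and $(-\frac12,\frac12)^{d-1}$ respectively. We take $u=1$ on $[-\frac14,\frac14]$, $\int v=0$ and $\vol\{v=1\}>0$. All the perturbations of $f_0$ below have $C^s$ norm $O(c_0)$ and $C^1$ norm $o(1)$. So they belong to the model if $c_0$ is small.

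\paragraph{The exponent $\rhq$ and the price of adaptation.}
Let $f_\zeta=f_0+\delta\sum_\nu\zeta_\nu b_\nu$, where the $\zeta_\nu$ are independent uniform signs, as in \cite{Ing}. Since $K\delta\to0$, the sign of $f_0$ changes only where $u=1$. Integrating in $x_1$ and using $\int v=0$, we obtain for every $\zeta$
\[
\Phi(f_\zeta)-\Phi(f_0)=\Delta:=\tfrac12\delta^2\textstyle\int v^2 .
\]
Under $P_0$, the inner product of the one-observation likelihood ratios for $\zeta$ and $\zeta'$ is $1+w\sum_\nu\zeta_\nu\zeta'_\nu$, where $w=\delta^2\int b_\nu^2/(1-f_0^2)\le2\delta^2K^{-d}$. The mixture $\bar P$ of the $n$-sample laws therefore satisfies
\[
1+\chi^2(\bar P,P_0^n)\le\exp(n^2w^2K^{d-1}/2)\le\exp(2c_0^4n^2K^{-4s-d-1}).
\]
With $K=\lceil n^{2/(4s+d+1)}\rceil$ and $c_0$ small, the divergence is at most $1$. This gives the lower bound $\Delta\asymp n^{-\rhq(s)}$.

For the second assertion we use the constrained risk argument of \cite{BL,EL}. Take $K=\lceil(n^2/\log n)^{1/(4s+d+1)}\rceil$ and $2c_0^4\le\gamma$. Then $1+\chi^2\le n^\gamma$ and $\Delta\asymp(\sqrt{\log n}/n)^{\rhq(s)}$. The event $E=\{\hat\Phi>\Phi(f_0)+\Delta/2\}$ has $P_0^n(E)\lesssim n^{-2\gamma}$ by Markov's inequality. By Cauchy--Schwarz, $\bar P(E)\to0$. So under $\bar P$ the error is at least $\Delta/2$ with probability tending to one.

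\paragraph{The exponent $\rhh$.}
We may assume $\rhh(s)\le1/2$, that is, $2s^2\le d$. Take
\[
K=\lceil n^{1/(2s+d)}\rceil,\qquad M=4\lceil\log_2n\rceil,\qquad \ell=\frac{2\delta}{\pi M},\qquad\mu=c_0\ell^{s-1}.
\]
The inverse of $y\mapsto y+\mu\sin y$ has the form $z\mapsto z+\mu\phi_\mu(z)$, where $\phi_\mu$ and each of its derivatives are bounded uniformly in $\mu\le1/2$. Let $\chi$ be a smooth cutoff that is supported in $[-\frac18,\frac18]$ and equals $1$ on $[-\frac1{16},\frac1{16}]$. Put
\[
g(x_1)=F(x_1)+c_0\ell^s\phi_\mu(x_1/\ell)\chi(x_1),\qquad f_t=g+\sum_\nu t_\nu b_\nu,\qquad|t_\nu|\le\delta .
\]
Near $0$, the function $g$ is increasing, with inverse $y\mapsto y+c_0\ell^s\sin(y/\ell)$. Hence, for $|y|\le\delta$, the function $W(y)=\int_{|x_1|\le1/(4K)}(g+y)_+\,dx_1$ satisfies $W''(y)=1+\mu\cos(y/\ell)$. In the rest of the slab the sign of $f_t$ does not depend on $t$. It follows that the contribution of cube $\nu$ to $\Phi(f_t)$ is a quadratic polynomial in $t_\nu$ minus
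\[
K^{1-d}c_0\ell^{s+1}\int\cos\{t_\nu v(y)/\ell\}\,dy .
\]

Draw the $t_\nu$ independently from one of the two priors of Lemma \ref{lem:mix}, on the points $\pi\ell(j-M/2)$, $0\le j\le M$. The polynomial has the same mean under both priors. As $4$ divides $M$, the binomial theorem gives
\[
\int\cos(tv/\ell)\,d(\pi_0-\pi_1)(t)=2\sin^M(\pi v/2)\ge2\cdot1\{v=1\}.
\]
So the two prior means of $\Phi(f_t)$ differ by
\[
\Delta\gtrsim\ell^{s+1}\asymp n^{-\rhh(s)}(\log n)^{-(s+1)}.
\]
Each cube's contribution is $K^{-d}$-Lipschitz in $t_\nu$. The prior standard deviations are thus at most $\delta K^{-(d+1)/2}$, which is $o(\Delta)$ because $s^2<(d+1)/2$. Finally, $2nK^{-d}\delta^2\le1/4$ for small $c_0$. By Lemma \ref{lem:mix}, the total variation distance between the mixtures is at most $2K^{d-1}2^{-M}\to0$, and the risk is $\gtrsim\Delta$. \qed

\subsection*{Proof of Proposition \ref{prop:margin}}

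Let $K=\lceil n^{1/(2s+d)+\gamma}\rceil$ with $\gamma=\epsilon/(2s)$. Put $\delta=c_0K^{-s}$ and $r=K^{-s/d}$. Let $q\in C^s(\T^d)$ equal $|x|^s$ near $0$ and be positive elsewhere. Let $\chi$ be smooth, with values in $[0,1]$, equal to $0$ for $|x|\le1$ and to $1$ for $|x|\ge2$. Put $g(x)=\delta/2+c_0\chi(x/r)q(x)$, with $c_0$ so small that $g\le1/2$. By scaling, $\|g\|_{C^s}$ is bounded uniformly in $r$.

Place $I\asymp K^{d-s}$ disjoint cubes of side $1/K$ in the ball $|x|\le r$. Let $b$ be a smooth bump on $(-\frac12,\frac12)^d$ that equals $1-12|y|^2$ for $|y|\le\frac14$ and lies in $[0,\frac14)$ elsewhere. On cube $\nu$, in rescaled coordinates, let $f=\frac\delta2(1-\lambda_\nu b)$. Outside the cubes let $f=g$. Draw the $\lambda_\nu$ from the priors of Lemma \ref{lem:mix} on the points $j/(M-\frac12)$, $0\le j\le M$. Here $M\ge2$ is fixed, so these points lie in $[0,2]$.

We check the margin condition. If $|1-\lambda b|\le z\le1/2$, then $\lambda\ge1/2$ and $b\ge1/4$. So $|y|^2$ is confined to an interval of length $O(z)$, and this set has volume $O(z)$. For $t\le\delta/4$ we get $\vol\{|f|\le t\}\lesssim IK^{-d}t/\delta\lesssim t$. For $\delta/4<t\le1$ we get $\vol\{|f|\le t\}\lesssim r^d+t^{d/s}\lesssim t$. The constants do not depend on $M$.

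Now $\int(1-\lambda b)_+$ is an affine function of $\lambda$ plus $\int(\lambda b-1)_+$. The last integral is nonzero only at the point $j=M$. So the prior means of $\Phi(f)$ differ by $\Delta\asymp I\delta K^{-d}\asymp K^{-2s}$. The prior standard deviations are $O(\Delta I^{-1/2})$. Since $nK^{-d}\delta^2\lesssim n^{-\gamma}$, Lemma \ref{lem:mix} applies when $M$ is a large enough constant, and gives the bound $K^{-2s}\asymp n^{-2s/(2s+d)-\epsilon}$. \qed

\section{Proof of Lemmas}

\subsection*{Proof of Lemma \ref{lem:rem}}

Let $g$ be one of $f$, $f_H$ and $\hat f$. A wavelet whose supporting cube misses $\Sigma_g$ has integral zero over $\{g>0\}$. By Lemma \ref{lem:geom}, (W1) and (W2),
\[
\Big|\int_{\{g>0\}}(f-f_H)\Big|\lesssim\sum_{K>H}K^{d-1}K^{-s_0-d/2}K^{-d/2}\lesssim H^{-1-s_0}.
\]
Also, $\Phi(f)-\Phi(f_H)$ lies between the values of this integral at $g=f_H$ and at $g=f$. So replacing $f$ by $f_H$ changes $R$ by $O(H^{-1-s_0})$.

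Apply Lemma \ref{lem:taylor} at $\hat f$, with $h=f_H-\hat f$. It remains to bound $\Gamma_5(g;h^5)$ for $g=\hat f+th$, $0\le t\le1$. By \eqref{eq:blocks},
\[
\|\nabla^kh\|_\infty\lessapprox L^{k-s_0}+H^{k-s_0},\qquad 0\le k\le4 .
\]
Put $S=\max\{L,H^{1-(s_0-1)/3}\}$. Since $L^{s_0}\asymp H$, for $0\le k\le3$ we obtain
\[
\|\nabla^kh\|_\infty\lessapprox H^{-1}S^k,\qquad\|\nabla^{k+1}g\|_\infty\lessapprox S^k .
\]
On $\Sigma_g$ the gradient of $g$ is bounded away from zero. So each of the three derivatives in $D_g^3(h^5)$ costs a factor $S$, up to logarithms. Since $\Sigma_g$ has bounded area,
\[
|\Gamma_5(g;h^5)|\lessapprox H^{-5}S^3=\max\{H^{-5}L^3,H^{-1-s_0}\}.\qquad\qed
\]

\subsection*{Proof of Lemma \ref{lem:tuple}}

Write $[u]_K=\sum_{k\le2}K^{-k}|\nabla^ku|$. By \eqref{eq:blocks} and the Leibniz rule,
\begin{equation}\label{eq:form}
|\Gamma_m(\hat f;u_1\cdots u_m)|\lesssim K_1^{m-2}\int_{\hat\Sigma}\prod_{i=1}^m[u_i]_{K_i}\,d\mathcal H^{d-1}.
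\end{equation}
For $K>L$, (W1) and Lemma \ref{lem:geom} give
\[
\int_{\hat\Sigma}[h_K]_K^2\,d\mathcal H^{d-1}\lesssim\sum_{\psi\in\Lambda_K}\theta_\psi^2K^dK^{1-d}=e_K^2 .
\]
Also $[h_K]_K\lesssim a_K$ everywhere. The two bounds on $T_\bK$ now follow from Cauchy--Schwarz.

For the stochastic error, write $\hat\theta^{(i)}=\theta+\xi^{(i)}$. The vectors $\xi^{(i)}$ are independent and centred. Their covariance matrices are at most $B/n$ times the identity, because $\E[Z^2u(X)^2]\le B\int u^2$ for every $u$. By multilinearity, $\hat T_\bK-T_\bK$ is the sum, over nonempty sets $A\subset\{1,\dots,m\}$, of
\[
U_A=\sum_{(\psi_i)_{i\in A}}c\big((\psi_i)\big)\prod_{i\in A}\xi^{(i)}_{\psi_i},\qquad
c\big((\psi_i)\big)=\Gamma_m\Big(\hat f;\prod_{i\in A}\psi_i\prod_{i\notin A}h_{K_i}\Big),
\]
where $\psi_i$ ranges over $\Psi_{K_i}$. The joint covariance is a tensor product, so $\E U_A^2\le(B/n)^{|A|}\sum c^2$.

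We count the coefficients by binning at the finest resolution $K_A=\max_{i\in A}K_i$. A coefficient vanishes unless the supports of the $\psi_i$ share a point of $\hat\Sigma$. There are $O(K_A^{d-1})$ choices for the finest $\psi_i$, and then $O(1)$ choices for the others. The common part of the supports carries area $O(K_A^{1-d})$. By \eqref{eq:form},
\[
\|U_A\|_P\lesssim K_1^{m-2}K_A^{-(d-1)/2}\prod_{i\in A}(K_i^d/n)^{1/2}\prod_{i\notin A}a_{K_i}.
\]
Now $K^{-s_0}\asymp(L/K)^{s_0+d/2}(K^d/n)^{1/2}$. If $K_A<K_1$, then $1\notin A$, and we gain the factor $(L/K_1)^{s_0+d/2}\le(K_A/K_1)^{(d-1)/2}$. In all cases, therefore, $\|U_A\|_P$ is at most a multiple of
\[
K_1^{m-2-(d-1)/2}\prod_{i=1}^m(K_i^d/n)^{1/2}=N(\bK),
\]
times one factor $\sqrt{\log n}$ for each $i\notin A$ with $K_i=L$. There are at most three such $i$. \qed

\subsection*{Proof of Lemma \ref{lem:exp}}

We have $\rhq'(\sigma)=\rhq(\sigma)\{1-\rhq(\sigma)\}/\sigma\le1/(4\sigma)$ and $m(s-1)+2+\sigma-s\le m\sigma$. So the derivative in $\sigma$ of the numerator of $\vartheta_m$ is at least $m/2-2\rhq(\sigma)$. This is positive because $\rhq(\bar s)\le5/9$. We turn to the four quantities.

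The first exceeds $\rhh(s)$ for $1<s<3$, since $5s-3-s(s+1)=(s-1)(3-s)$. For $s\ge3$ it is at least $4s/(2s+d)>\rhq(s)$.

For the second, put $x=2/(4s+d+1)$ and $y=s/(2s+d)$. The quantity equals $(2s-1)x+y$, while $\rhq=2sx$ and $\rhh=(s+1)y$. If $y>x$, it exceeds $\rhq$. If $y\le x$, it is at least $2sy>\rhh$.

For the third, put $D=d+1$, so that
\[
\vartheta_3(s,s)=\frac{(3s-1)(4s+3D)}{(2D+1)(4s+D)}.
\]
This exceeds $\rhq(s)$ if and only if $(3-s)D<12s^2-8s$. Suppose that this inequality fails. After clearing denominators, $\vartheta_3(s,s)-\rhh(s)$ has the sign of
\[
D\big\{(2s-1)(3-s)D-8s^3+21s^2-20s+3\big\}+4s(5s-1)(s-1).
\]
The expression in braces is at least
\[
(2s-1)(12s^2-8s)-8s^3+21s^2-20s+3=(s-1)(16s^2+9s-3)>0 .
\]
So $\vartheta_3(s,s)>\rhh(s)$ in this case.

Finally, for $s\ge2$ and $d\ge3$,
\[
\frac{\vartheta_4(s,s)}{\vartheta_3(s,s)}=\frac{4s-2}{3s-1}\cdot\frac{4-2\rhq}{3-2\rhq}\cdot\frac{3+2d}{5+3d}\ge\frac65\cdot\frac43\cdot\frac9{14}>1.\qquad\qed
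\]

\subsection*{Proof of Lemma \ref{lem:proxy}}

The statistic $\hat e_K^2/K$ has mean $e_K^2/K$ and kernel $zz'\sum_{\psi\in\Lambda_K}\psi(x)\psi(x')$. Let $x_n$ be a large multiple of $\log n$, and use the Hoeffding decomposition.

The linear part is twice a centred average of $Z\sum_{\psi\in\Lambda_K}\theta_\psi\psi(X)$. This variable is bounded by a constant and has variance at most $Be_K^2/K$. By Bernstein's inequality, with probability at least $1-n^{-2}$ the linear part contributes to $|\hat e_K^2-e_K^2|$ at most
\[
C\big(e_K\sqrt{Kx_n/n}+Kx_n/n\big)\le e_K^2/2+C'\tau_K^2 .
\]

For the degenerate part, (W1) and $|\Lambda_K|\lesssim K^{d-1}$ show that the four norms in Lemma \ref{lem:glz} are of order at most $K^{(d-1)/2}$, $1$, $K^{d/2}$ and $K^d$. With probability at least $1-n^{-2}$, this part therefore contributes at most a multiple of
\[
\frac K{n^2}\Big(nK^{(d-1)/2}x_n^{1/2}+nx_n+n^{1/2}K^{d/2}x_n^{3/2}+K^dx_n^2\Big)\lesssim\tau_K^2 .
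\]
The last step uses $L<K\le n^{2/(d+5)}$.

By a union bound, with probability at least $1-1/n$ we have $|\hat e_K^2-e_K^2|\le e_K^2/2+C\tau_K^2$ for all tested $K$. On this event, \eqref{eq:apriori} shows that $\sigma=s$ passes every test when $C_*$ is large. Hence $\hat s\ge s$. Since $\hat s$ also passes every test, $e_K\lesssim K^{-\hat s}+\tau_K$ for the tested $K$. Combining this with \eqref{eq:apriori} gives \eqref{eq:energy} for these $K$. For $K>n^{2/(d+5)}$ we have $\tau_K\ge K^{-s}$, and \eqref{eq:apriori} alone suffices. \qed

\section{Technical Lemmas}

\begin{lemma}\label{lem:geom}
Let $\|g\|_{C^{1+\alpha}}\le C_1$ and $|g|+|\nabla g|\ge1/C_1$. For $r\le1$, the set $\Sigma_g$ has area at most $Cr^{d-1}$ inside any cube of side $r$. It meets at most $Cr^{1-d}$ cubes of a grid of mesh $r$. The constant $C$ depends only on $d$, $\alpha$ and $C_1$.
\end{lemma}

\begin{proof}
Cover $\T^d$ by boundedly many cubes of a small fixed side. In each cube that meets $\Sigma_g$, some partial derivative of $g$ has constant sign and is bounded away from zero. There $\Sigma_g$ is contained in a graph with bounded Lipschitz constant. Both claims hold for such graphs.
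\end{proof}

\begin{lemma}\label{lem:taylor}
Let $g,h\in C^4$, and suppose that $|g+th|+|\nabla(g+th)|>0$ on $\T^d$ for all $t\in[0,1]$. Then
\[
\Phi(g+h)=\int_{\{g>0\}}(g+h)+\sum_{m=2}^4\frac{\Gamma_m(g;h^m)}{m!}+\int_0^1\frac{(1-t)^4}{4!}\,\Gamma_5(g+th;h^5)\,dt .
\]
\end{lemma}

\begin{proof}
Let $\kappa_\epsilon$ be a smooth probability density supported in $[-\epsilon,\epsilon]$. Let $\varphi_\epsilon$ be its convolution with $y\mapsto y_+$, and put $g_t=g+th$. For $k\ge1$ and small $\epsilon$,
\[
\kappa_\epsilon^{(k)}(g_t)=|\nabla g_t|^{-2}\,\nabla g_t\cdot\nabla\{\kappa_\epsilon^{(k-1)}(g_t)\}.
\]
So for $2\le m\le5$, integration by parts gives
\[
\frac{d^m}{dt^m}\int\varphi_\epsilon(g_t)=\int\kappa_\epsilon^{(m-2)}(g_t)\,h^m=\int\kappa_\epsilon(g_t)\,D_{g_t}^{m-2}(h^m).
\]
By the coarea formula, the right side converges boundedly to $\Gamma_m(g_t;h^m)$ as $\epsilon\to0$. Apply Taylor's formula to $t\mapsto\int\varphi_\epsilon(g_t)$ and pass to the limit.
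\end{proof}

\begin{lemma}[\cite{GLZ}; see also Theorem 3.4 of \cite{HRB}]\label{lem:glz}
Let $W_1,\dots,W_n$ be i.i.d.\ with law $P$, and let $k$ be a bounded, symmetric, degenerate kernel. Put
\[
A_1=\|k\|_{L^2(P\otimes P)},\quad A_2=\|k\|_{L^2(P)\to L^2(P)},\quad A_3=\sup_w\|k(w,\cdot)\|_{L^2(P)},\quad A_4=\|k\|_\infty .
\]
There is a universal constant $C$ such that, for all $x>0$, with probability at least $1-Ce^{-x}$,
\[
\Big|\sum_{i\ne j}k(W_i,W_j)\Big|\le C\big(nA_1x^{1/2}+nA_2x+n^{1/2}A_3x^{3/2}+A_4x^2\big).
\]
\end{lemma}

The last lemma is a version of the moment matching method of \cite{LNS,CL}.

\begin{lemma}\label{lem:mix}
Let $X$ be uniform, and let $Z\in\{-1,1\}$ have conditional mean $f_t=g+\sum_{\nu=1}^It_\nu b_\nu$. Suppose that $|g|\le1/2$, that $|b_\nu|\le1$, and that the $b_\nu$ are supported in disjoint cubes of side $1/K$. Let $y_0,\dots,y_M$ be an arithmetic progression in $[-\delta,\delta]$, with $\delta\le1/4$. For $i\in\{0,1\}$, let $\pi_i$ give mass $2^{1-M}\binom Mj$ to each $y_j$ with $j\equiv i\pmod 2$.

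The priors $\pi_0$ and $\pi_1$ have the same moments of every order below $M$. Draw the $t_\nu$ independently from $\pi_i$. If $z=2nK^{-d}\delta^2\le1/2$, the two mixtures of $n$-sample laws are within total variation distance $2Iz^{M/2}$. Suppose further that this bound tends to zero, that the prior means of $\Phi(f_t)$ differ by $\Delta$, and that its prior standard deviations are $o(\Delta)$. Then every estimator has root mean squared error $\gtrsim\Delta$ at some $f_t$.
\end{lemma}

\begin{proof}
Integration against $\pi_0-\pi_1$ is a multiple of an $M$th finite difference, so the moments of order below $M$ agree.

Condition on all the $X_i$. The labels in different cubes are then independent under both mixtures. In a cube containing $N$ points, the likelihood ratio with respect to $g$ is $\prod_i(1+t_\nu U_i)$, where $U_i=Z_ib_\nu(X_i)/\{1+Z_ig(X_i)\}$. Under $g$ the $U_i$ are independent and centred, with variance at most $2$. Their products over distinct index sets are orthogonal. So the squared $L^2$ distance between the two mixed likelihood ratios is at most $4\sum_{k\ge M}\binom Nk(2\delta^2)^k$.

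Since $\E\binom Nk\le(nK^{-d})^k$, the expectation of this bound is at most $8z^M$. By Cauchy--Schwarz, the expected total variation distance for one cube is at most $2z^{M/2}$. Summing over the cubes gives the stated bound.

For the last claim, compare the estimator with the midpoint of the two prior means. By Chebyshev's inequality, an estimator with error $o(\Delta)$ at every $f_t$ would give a consistent test between the two mixtures. This is impossible when their total variation distance tends to zero.
\end{proof}

\end{document}
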